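\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=.9in]{geometry}

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\wh}{\widehat}
\newcommand{\ov}{\overline}
\newcommand{\ZZ}{\mathcal Z}
\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\Gl}{Gl}
\DeclareMathOperator{\FC}{FC}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}
\title{Growth Degree and Rigidity Results for Virtually Nilpotent Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

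\begin{abstract}
Let $G$ be a finitely generated group of polynomial growth and let $H$ be any discrete group with $C^*(G)\cong C^*(H)$. We prove that $H$ is finitely generated and has polynomial growth of the same degree. The proof reads the ranks of the lower central series from the primitive spectrum. When $G$ is torsion-free and nilpotent, of any class, we recover its entire graded Lie ring, and hence its asymptotic cone. This gives large families of $C^*$-superrigid groups in every nilpotency class, including the lower central quotients of orientable surface groups.
\end{abstract}

\maketitle

\section{Introduction}

How much of a discrete group $G$ can be read from $C^*(G)$? The strongest answer is that $G$ is \emph{$C^*$-superrigid}, meaning that $C^*(G)\cong C^*(H)$ forces $G\cong H$. This holds for torsion-free abelian groups \cite{Sch74}, for finitely generated torsion-free $2$-step nilpotent groups \cite{ER18}, for free nilpotent groups \cite{Oml20}, and for the wallpaper groups \cite{CLMW25}. For reduced algebras, it fails for some torsion-free groups \cite{CHS26}.

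Beyond such families, one asks which invariants of the group survive. Chan, Lippert, Moutzouris and Weld \cite{CLMW25} showed that the Hirsch length $h(G)$ of a finitely generated virtually abelian group is the nuclear dimension of $C^*(G)$. So it is a $C^*$-invariant. Eckhardt and Raum \cite{ER18} showed that $C^*(G)$ detects whether $G$ is finitely generated, torsion-free and nilpotent, and that it then determines the factors of the \emph{upper} central series.

The large-scale geometry of a nilpotent group is governed instead by its \emph{lower} central series. For a virtually abelian group, the Hirsch length equals the degree of growth. Our first result shows that the degree of growth is a $C^*$-invariant for every group of polynomial growth.

\begin{introthm}[Theorem \ref{thm:growth}]
Let $G$ be a finitely generated group of polynomial growth and let $H$ be a discrete group with $C^*(G)\cong C^*(H)$. Then $H$ is finitely generated and has polynomial growth of the same degree. Moreover, the lower central factors of finite index torsion-free nilpotent subgroups of $G$ and $H$ have the same ranks.
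\end{introthm}

In \cite{CLMW25}, the Hirsch length is found as the dimension of a space of finite dimensional irreducible representations. For the Heisenberg group these spaces have dimension $2$, whereas the Hirsch length is $3$ and the degree of growth is $4$. We use instead the failure of the Hausdorff property near the trivial representation. Theorem A depends only on the primitive spectrum with this base point.

Adding $K$-theory, we recover commutators as well. For a nilpotent group $G$, let $\gr(G)$ be the graded Lie ring of its lower central series, taken modulo torsion as in Section \ref{ssec:nilpotent}. By Pansu \cite{Pan83}, the asymptotic cone of $G$ is the Carnot group with Lie algebra $\gr(G)\otimes\R$. This Lie algebra is a quasi-isometry invariant \cite{Pan89}. Our second result is a $C^*$-algebraic counterpart of that theorem, and it holds over $\Z$.

\begin{introthm}[Theorem \ref{thm:lie}]
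Let $G$ be a finitely generated torsion-free nilpotent group and let $H$ be a discrete group with $C^*(G)\cong C^*(H)$. Then $\gr(G)\cong\gr(H)$ as graded Lie rings. In particular, the asymptotic cones of $G$ and $H$ are bi-Lipschitz homeomorphic.
\end{introthm}

The class $2$ case is the superrigidity theorem of \cite{ER18}. Their proof, like ours, studies the $K$-theory of $C^*(G)$ as a bundle over the dual of the center. In class $2$ the fibers are noncommutative tori. In higher class we control the fibers with an index formula, which forces any isomorphism to be linear on central commutators.

We close with applications. Theorem B shows that a torsion-free nilpotent group is $C^*$-superrigid whenever its graded Lie ring determines it. This covers a family that contains the groups of both \cite{ER18} and \cite{Oml20}, as well as all lower central quotients of closed orientable surface groups. It also shows that lattices in Carnot groups with isomorphic $C^*$-algebras are commensurable.

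\section{Preliminaries}

\subsection{Group $C^*$-algebras.}
Suppose $G$ is countable and amenable, and the full or reduced algebra of $H$ is isomorphic to $C^*(G)$. Then $C^*_r(H)$ is separable and nuclear, so $H$ is countable and amenable \cite{Lan73}. We therefore consider only countable amenable groups and identify the two algebras. We write $\tau_G$ for the canonical faithful trace and $\varepsilon_G$ for the trivial representation.

Set $P(G)=\Prim C^*(G)$. This is a compact, usually non-Hausdorff, space with base point $o=\ker\varepsilon_G$. If $K\unlhd G$, then $P(G/K)$ is a closed subset of $P(G)$ containing $o$.

An isomorphism $\Phi:C^*(G)\to C^*(H)$ is \emph{pointed} if $\varepsilon_H\circ\Phi=\varepsilon_G$. Any isomorphism becomes pointed after composition with the automorphism $g\mapsto\ov{\varepsilon_H(\Phi(g))}\,g$ of $C^*(G)$. A pointed isomorphism gives a pointed homeomorphism $P(G)\cong P(H)$.

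\subsection{The Glimm space.}
Let $C\subseteq P(G)$ be closed and let $I_C$ be the corresponding ideal. The Dauns--Hofmann theorem \cite[Appendix A]{RW98} identifies the continuous functions on $C$ with the center of $C^*(G)/I_C$.

The \emph{Glimm space} $\Gl(G)$ is the spectrum of the center $\ZZ(C^*(G))$. It is compact and metrizable, and it depends only on the topology of $P(G)$. The natural surjection $q:P(G)\to\Gl(G)$ is continuous and closed, and every continuous function on $P(G)$ factors through it. We take $q(o)$ as the base point of $\Gl(G)$.

\begin{defn}
For a space $X$ with base point $o$, set
\[\partial X=\{x\in X: f(x)=f(o)\text{ for every continuous }f:X\to\mathbb C\}.\]
We write $\partial^jX$ for the $j$-th iterate.
\end{defn}

Thus $\partial P(G)=q^{-1}(q(o))$. If $o\in Y\subseteq X$, then restricting functions shows that $\partial Y\subseteq\partial X$.

\subsection{The $FC$-center.}
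Let $\FC(H)$ be the subgroup of elements of $H$ with finite conjugacy class. Its torsion elements form a subgroup $T$, which is the union of the finite normal subgroups of $H$. The quotient $\FC(H)/T$ is torsion-free abelian, and $\FC(H)$ is virtually abelian if it is finitely generated \cite[Section 14.5]{Rob96}.

The Fourier coefficients $\tau_H(ag^{-1})$ determine $a\in C^*(H)$. If they are supported on a subgroup $F$, then $a$ equals its conditional expectation onto $C^*(F)$. The coefficients of a central element form a square summable class function. Hence
\[\ZZ(C^*(H))=C^*(\FC(H))^H.\]

\subsection{Nilpotent groups and growth.}\label{ssec:nilpotent}
Let $G$ be finitely generated, torsion-free and nilpotent, with lower central series $G=\gamma_1(G)\geq\gamma_2(G)\geq\cdots$. A subgroup is \emph{isolated} if it contains all roots of its elements. The center $Z(G)$ is isolated. Let $\Gamma_k(G)$ be the smallest isolated subgroup containing $\gamma_k(G)$. Commutators make
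\[\gr(G)=\bigoplus_{k\geq1}\gr_k(G),\qquad \gr_k(G)=\Gamma_k(G)/\Gamma_{k+1}(G),\]
a graded Lie ring. Its additive group is free abelian, and $\gr(G)\otimes\Q$ is generated in degree one.

By Gromov's theorem \cite{Gro81}, a finitely generated group has polynomial growth if and only if it is virtually nilpotent. For such a group $G$, choose a finite index torsion-free nilpotent subgroup $N$. Let $c(G)$ be the class of $N$, and put $h_k(G)=h(N/\gamma_{k+1}(N))$. These numbers do not depend on $N$. By \cite{Bas72,Gui73}, the degree of growth of $G$ is
\begin{equation}\label{eq:degree}
\sum_{k\geq1}k\,\bigl(h_k(G)-h_{k-1}(G)\bigr).
\end{equation}

Roots in $N$ are unique, so $\FC(G)\cap N=Z(N)$. Therefore, if $G$ is infinite, then $\FC(G)$ is infinite and
\begin{equation}\label{eq:class}
c(G/\FC(G))=c(G)-1.
\end{equation}
If $G$ has no non-trivial finite normal subgroup, we take $N$ to be its Fitting subgroup. In that case $\FC(G)=Z(N)$, and $\Gl(G)$ is the quotient of the torus $\wh{Z(N)}$ by the finite group $G/N$.

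\subsection{$K$-theory.}\label{ssec:K}
Let $G$ be finitely generated, torsion-free and nilpotent. The assembly map $\mu:K_*(BG)\to K_*(C^*(G))$ is given by pairing with the Mishchenko bundle, and it is an isomorphism \cite{Ros83,HK01}. Composing $\mu^{-1}$ with the Chern character gives
\[\ch=\sum_i\ch_i:K_*(C^*(G))\to H_*(G;\Q).\]
This map is a rational isomorphism. It is natural for group homomorphisms and compatible with external products. For $g\in G$, it sends $[g]\in K_1(C^*(G))$ to the class of $g$ in $H_1(G;\Q)$.

For a central unitary $u\in C^*(G)$ and $\xi\in K_1(C^*(G))$, let $u\cdot\xi\in K_0(C^*(G))$ be the image of $[u]\otimes\xi$ under multiplication $\ZZ(C^*(G))\otimes C^*(G)\to C^*(G)$. It depends only on the homotopy class of $u$ in the center. For $z\in Z(G)$, the properties above give
\begin{equation}\label{eq:product}
\ch_2(z\cdot\xi)=z\cdot\ch_1(\xi),
\end{equation}
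where the right side is the Pontryagin product.

\section{Results on the $FC$-center}

In this section we recover the $FC$-center of a group, and the spectrum of the quotient by it. The strategy of removing one center at a time comes from \cite{ER18}. The recognition of a torus from its quotient by a finite group follows \cite[Section 6]{CLMW25}, where it is credited in part to Curda, Knudby, Raum, Thiel and White.

\begin{lemma}\label{lem:derived}
For every amenable group $H$, we have $\partial P(H)=P(H/\FC(H))$.
\end{lemma}
\begin{proof}
An irreducible representation $\pi$ that is trivial on $\FC(H)$ agrees with $\varepsilon_H$ on the center. Conversely, suppose $\pi$ agrees with $\varepsilon_H$ on the center, and let $S$ be a finite conjugacy class. The average of the unitaries $\pi(s)$, $s\in S$, is then the identity. By strict convexity of Hilbert space, each $\pi(s)$ is the identity.
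\end{proof}

\begin{lemma}\label{lem:glimm}
Let $H$ be amenable. Let $T$ be the torsion subgroup of $\FC(H)$, let $M=\FC(H)/T$, and let $Y$ be the connected component of the base point in $\Gl(H)$. The following are equivalent:
\begin{enumerate}
\item[(i)] $\FC(H)$ is finitely generated.
\item[(ii)] $Y$ is open, locally connected and finite dimensional.
\end{enumerate}
When they hold, $T$ is finite, $H$ acts on $M$ through a finite group $K$, and $Y=\Gl(H/T)=\wh M/K$. Every non-empty open subset of $Y$ then has dimension $h(\FC(H))$.
\end{lemma}
\begin{proof}
For a finite normal subgroup $F$, let $e_F=|F|^{-1}\sum_{g\in F}g$. Let $K$ be the closure of the image of $H$ in $\operatorname{Aut}(M)$. It is compact, since all orbits are finite.

Suppose $T$ is finite. Then $e_TC^*(H)=C^*(H/T)$ and $\FC(H/T)=M$. So $\Gl(H/T)=\wh M/K$ is open and closed in $\Gl(H)$. It is connected because $M$ is torsion-free, and hence equals $Y$. Under (i), $T$ is finite, $\wh M$ is a torus and $K$ is finite. This gives (ii) and the final assertions.

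Now assume (ii). The indicator function of $Y$ is a non-zero central projection lying below every $e_F$. Since $\tau_H(e_F)=1/|F|$, the orders $|F|$ are bounded. Thus $T$ is finite and $Y=\wh M/K$.

Let $M_0\leq M$ be a finitely generated $H$-invariant subgroup, of rank $s$. Some small $s$-dimensional cube in $\Hom(M_0,\R)$ maps injectively to $\wh{M_0}/K$. Lift it to $\Hom(M,\R)$ by a linear section of the restriction map. The lifted cube embeds in $Y$, so $s\leq\dim Y$. Hence $M$ has finite rank, and $K$ is finite.

The fixed set of a non-trivial element of $K$ is a proper closed subgroup of the connected group $\wh M$, so it has empty interior. Therefore some point has trivial stabilizer, and $\wh M\to Y$ is a local homeomorphism near that point. By homogeneity, $\wh M$ is locally connected. A compact, metrizable, connected and locally connected abelian group is a torus \cite[Chapter 8]{HM13}. So $M$ is free abelian of finite rank, which proves (i).
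\end{proof}

\begin{prop}\label{prop:hirsch}
Let $G$ be finitely generated and virtually nilpotent, and let $H$ be amenable. Suppose $P(G)$ and $P(H)$ are homeomorphic as pointed spaces. Then $H$ is finitely generated and virtually nilpotent, $h(H)=h(G)$ and $c(H)=c(G)$. If $G$ is torsion-free nilpotent, so is $H$.
\end{prop}
\begin{proof}
The Glimm spaces are homeomorphic as pointed spaces. By Lemma \ref{lem:glimm}, $\FC(H)$ is finitely generated and has the same Hirsch length as $\FC(G)$. By Lemma \ref{lem:derived}, $P(G/\FC(G))\cong P(H/\FC(H))$ as pointed spaces.

We induct on $c(G)$. If $G$ is finite, then $P(H/\FC(H))$ is a point. So $H=\FC(H)$, and this group is finite. If $G$ is infinite, the inductive hypothesis applies to the quotients by \eqref{eq:class}. The centralizer of $\FC(H)$ has finite index in $H$, and it is a central extension of a virtually nilpotent group. Thus $H$ is finitely generated and virtually nilpotent. Additivity of $h$ and \eqref{eq:class} give the two equalities.

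The last assertion is due to \cite{ER18}, and the same induction proves it. Here $\Gl(G)$ is a torus, say of dimension $r$. In the notation of Lemma \ref{lem:glimm}, connectedness gives $T=1$. Also $(M\otimes\Q)^K=H^1(\wh M/K;\Q)$ has dimension $r$, so $K$ is trivial. Hence $\FC(H)$ is central and free abelian, and we pass to the quotients.
\end{proof}

\section{Proof of the first main result}

Here is the plan. Proposition \ref{prop:hirsch} recovers the Hirsch length. To recover all the numbers $h_k$, we must locate the quotient by the last term of the lower central series inside the spectrum. We characterize it, near the base point, by the number of times $\partial$ can be applied before only a finite set remains.

\subsection{Fibers converging to the base point.}
The next lemma is the key step. It says that $\partial$ cannot tell a convergent sequence of fibers from the whole quotient group that they determine.

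\begin{lemma}\label{lem:hull}
Let $G$ be finitely generated and virtually nilpotent, with no non-trivial finite normal subgroup. Let $N$ be its Fitting subgroup and put $Z=Z(N)$. Suppose $\theta_n\to1$ in $\wh Z$, and set
\[K=\{z\in Z:\text{ for each }g\in G,\ \theta_n(gzg^{-1})=1\text{ for all large }n\}.\]
Then $K\unlhd G$ and $N/K$ is torsion-free. If a closed set $C\subseteq P(G)$ contains the fiber $q^{-1}([\theta_n])$ for every $n$, then $o\in C$ and
\[\partial P(G/K)\subseteq\partial C.\]
\end{lemma}
\begin{proof}
Clearly $K\unlhd G$. A sequence of $m$-th roots of unity that converges to $1$ is eventually $1$. So $K$ is isolated in $Z$, and hence in $N$.

Let $\omega_n$ be the state on $C^*(G)$ that equals $\theta_n$ on $Z$ and vanishes on $G\setminus Z$. In its GNS representation, the center acts by evaluation at $[\theta_n]$. So $\omega_n$ factors through $B=C^*(G)/I_C$. The states $\omega_n$ converge weak$^*$ to the pullback $\omega$ of $\tau_{G/Z}$, which therefore also factors through $B$. Since $\tau_{G/Z}$ is faithful, $C^*(G/Z)$ is a quotient of $B$. In particular, $o\in C$.

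Let $f$ be a continuous function on $C$, viewed as a central element of $B$. Let $f_0$ be its image in $C^*(G/Z)$. Suppose the Fourier coefficient $\omega(fg^{-1})$ of $f_0$ is non-zero, so that $gZ\in\FC(G/Z)$.

Choose a finite index subgroup $N_0\leq N$, normal in $G$, which centralizes the finitely generated group $\FC(G/Z)$. For $x\in N_0$, the commutator $[g,x]=gxg^{-1}x^{-1}$ lies in $Z$. The state $\omega_n$ is invariant under conjugation by $N$, and $\omega_n(bz)=\omega_n(b)\theta_n(z)$ for $b\in B$ and $z\in Z$. As $f$ is central,
\[\omega_n(fg^{-1})=\omega_n(f\,xg^{-1}x^{-1})=\omega_n(fg^{-1}[g,x])=\theta_n([g,x])\,\omega_n(fg^{-1}).\]
The left side has a non-zero limit. Thus $\theta_n([g,x])=1$ for all large $n$.

The coefficients of $f_0$ form a class function, so the same holds for every conjugate of $g$. Since $N_0$ is normal, it follows that $[g,x]\in K$ for all $x\in N_0$. Hence $g$ belongs to the preimage $F$ of $\FC(G/K)$ in $G$.

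We have $Z\leq F$, and we have shown that $f_0\in C^*(F/Z)$. Therefore $f$ is constant on $P(G/F)$, which equals $\partial P(G/K)$ by Lemma \ref{lem:derived}.
\end{proof}

\subsection{Localizing at the base point.}
Our induction only retains information near $\partial P(G)$, so we work with the following relation.

\begin{defn}
Two finitely generated virtually nilpotent groups $G$ and $H$ are \emph{locally equivalent} if there is a pointed homeomorphism $\varphi:U\to V$, where $U\subseteq P(G)$ and $V\subseteq P(H)$ are closed sets whose interiors contain $\partial P(G)$ and $\partial P(H)$, respectively.
\end{defn}

\begin{lemma}\label{lem:local}
In this situation, there are open neighborhoods $Y\subseteq\Gl(G)$ and $Y'\subseteq\Gl(H)$ of the base points such that $\varphi$ maps $q^{-1}(Y)$ onto $q^{-1}(Y')$, takes fibers onto fibers, and induces a homeomorphism $Y\to Y'$. Moreover, $h(G)=h(H)$ and $c(G)=c(H)$.
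\end{lemma}
\begin{proof}
Since $q$ is closed, the base point has an open neighborhood $Y_0$ with $q^{-1}(Y_0)\subseteq U^\circ$. Call two points of $U$ equivalent if no continuous function on $U$ separates them.

We claim that $q^{-1}(y)$ is an equivalence class for each $y\in Y_0$. Functions pulled back from $\Gl(G)$ separate it from all other points. Given a continuous function $f$ on $U$, choose a continuous $g$ on $\Gl(G)$ with $g(y)=1$ and support in $Y_0$. Then $(g\circ q)f$ extends by zero to a continuous function on $P(G)$, so it is constant on $q^{-1}(y)$. This proves the claim.

Choose $Y_0'$ for $V$ in the same way. As $\varphi$ preserves equivalence classes, the open set $q^{-1}(Y_0)\cap\varphi^{-1}(q^{-1}(Y_0'))$ is a union of fibers. So is its image under $\varphi$. The maps $q$ are quotient maps, and the first assertion follows.

Comparing dimensions near the base points gives $h(\FC(G))=h(\FC(H))$, by Lemma \ref{lem:glimm}. Also, $\varphi$ maps $P(G/\FC(G))$ onto $P(H/\FC(H))$. Now apply Proposition \ref{prop:hirsch} and \eqref{eq:class}.
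\end{proof}

\begin{prop}\label{prop:ranks}
If $G$ and $H$ are locally equivalent, then $h_k(G)=h_k(H)$ for all $k$.
\end{prop}
\begin{proof}
We induct on $c=c(G)=c(H)$. For $k\geq c$, the assertion is that $h(G)=h(H)$, which we know. So assume $c\geq2$.

By Lemma \ref{lem:local}, we may take $U$ and $V$ to be the preimages of arbitrarily small corresponding compact neighborhoods of the base points. By Lemma \ref{lem:glimm}, we may then factor out the maximal finite normal subgroups of $G$ and $H$. Let $N_G$ and $N_H$ be the Fitting subgroups, and set
\[X_G=P(G/\gamma_c(N_G)),\qquad X_H=P(H/\gamma_c(N_H)).\]
The set $X_G$ is the union of the fibers $q^{-1}([\theta])$ with $\theta$ trivial on $\gamma_c(N_G)$, and likewise for $X_H$.

Let $C=\varphi(X_G\cap U)$. It is closed and is a union of fibers. By Lemma \ref{lem:derived} and \eqref{eq:class}, $\partial^{c-1}X_G$ is the spectrum of a finite group. Hence $\partial^{c-1}C$ is finite.

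We claim that $C$ is contained in $X_H$ over some neighborhood of the base point. Otherwise, there are characters $\theta_n\to1$ of $Z(N_H)$, each non-trivial on $\gamma_c(N_H)$, whose fibers lie in $C$. Form $K$ as in Lemma \ref{lem:hull}. Since $\gamma_c(N_H)$ is finitely generated, it is not contained in $K$. So the torsion-free group $N_H/K$ has class $c$. It follows that $\partial^{c-1}P(H/K)$ is the spectrum of an infinite finitely generated virtually abelian group, and is therefore infinite. But Lemma \ref{lem:hull} and the monotonicity of $\partial$ give
\[\partial^{c-1}P(H/K)\subseteq\partial^{c-1}C.\]
This contradiction proves the claim.

The claim applies to $\varphi^{-1}$ as well. After shrinking $U$ and $V$, we therefore have $\varphi(X_G\cap U)=X_H\cap V$. Since $\partial X_G\subseteq\partial P(G)$, the set $X_G\cap U$ is a closed neighborhood of $\partial X_G$ in $X_G$. The same holds for $H$. Thus $G/\gamma_c(N_G)$ and $H/\gamma_c(N_H)$ are locally equivalent. Passing to these quotients lowers $c$ by one and does not change $h_k$ for $k<c$, so induction finishes the proof.
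\end{proof}

\begin{thm}\label{thm:growth}
Let $G$ be a finitely generated group of polynomial growth. Suppose that $C^*(G)\cong C^*(H)$, or just that $H$ is countable and amenable and $P(G)\cong P(H)$ as pointed spaces. Then $H$ is finitely generated and virtually nilpotent, and $h_k(H)=h_k(G)$ for all $k$. In particular, $G$ and $H$ have the same degree of growth.
\end{thm}
\begin{proof}
Combine Propositions \ref{prop:hirsch} and \ref{prop:ranks} with \eqref{eq:degree}.
\end{proof}

\begin{ex}
Let $F$ be the free nilpotent group of rank $2$ and class $3$. Let $L=\Z^3\rtimes\Z$, where $\Z$ acts by a single unipotent Jordan block. Write $\mathcal H_3$ and $\mathcal H_5$ for the integer Heisenberg groups of Hirsch length $3$ and $5$. Consider
\[G_1=F\times\mathcal H_5,\qquad G_2=L\times\mathcal H_3\times\mathcal H_3.\]
Both groups have Hirsch length $10$, first Betti number $6$, center $\Z^3$ and central quotient $\mathcal H_3\times\Z^4$. So these invariants, and the upper central factors, do not separate them. Their lower central ranks are $(6,2,2)$ and $(6,3,1)$, giving degrees of growth $16$ and $15$. Hence $C^*(G_1)\not\cong C^*(G_2)$.
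\end{ex}

\section{Traces and commutators}

Throughout this section, groups are finitely generated, torsion-free and nilpotent. Put $Z=Z(G)$ and $\ov G=G/Z$. The class of this central extension lies in $H^2(\ov G;Z)$, and it defines a map
\[e=e_G:H_2(\ov G;\Q)\to Z\otimes\Q.\]
By the five-term exact sequence, the image of $e$ is $(Z\cap\Gamma_2(G))\otimes\Q$. If $z,g\in G$ and the image $\ov z$ is central in $\ov G$, then
\begin{equation}\label{eq:commutator}
e(\ov z\cdot\ov g)=\pm[z,g].
\end{equation}
The signs here and below depend only on conventions, which we fix once for all groups.

\subsection{Moving $K$-theory between fibers.}
Let $\exp:\Hom(Z,\R)\to\wh Z$ be the universal covering map. For a compact set $B\subseteq\Hom(Z,\R)$, let $A_B=A^G_B$ be the quotient of $C(B)\otimes C^*(G)$ in which each $f\in C(\wh Z)=C^*(Z)$ is identified with $f\circ\exp\in C(B)$. We abbreviate $A_{\{t\}}$ to $A_t$. This is a twisted group algebra of $\ov G$, so it has a tracial state. In particular, $A_0=C^*(\ov G)$.

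The next two results are known in closely related forms. For the first, see \cite{PR92,ENO09}. The second goes back to Elliott \cite{Ell84} for abelian $\ov G$, and to the twisted index theorem in general \cite{Mat99,HS08}. We include derivations of the versions we need.

\begin{lemma}\label{lem:transport}
If $B$ is compact and contractible and $t\in B$, then evaluation $A_B\to A_t$ is an isomorphism on $K$-theory.
\end{lemma}
\begin{proof}
There is a series $Z=G_0\leq G_1\leq\dots\leq G_n=G$ with $G_i=G_{i-1}\rtimes\Z$. Thus $A_B$ and $A_t$ are obtained from $C(B)$ and $\mathbb C$ by $n$ successive crossed products by $\Z$, compatibly with evaluation. The map $C(B)\to\mathbb C$ is an isomorphism on $K$-theory. Apply the Pimsner--Voiculescu sequence \cite{PV80} and the five lemma $n$ times.
\end{proof}

Given $x\in K_0(C^*(\ov G))$, choose a compact contractible set $B$ containing $0$ and $t$. Lift $x$ to $K_0(A_B)$ and evaluate at $t$ to obtain $x_t\in K_0(A_t)$. Any two choices of $B$ lie in a common ball, so $x_t$ is well defined.

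\begin{prop}\label{prop:index}
For every $t\in\Hom(Z,\R)$ and every tracial state $\tau$ on $A_t$,
\[\tau(x_t)=p_x^G(t):=\sum_{j\geq0}\frac1{j!}\bigl\langle(\pm\,t\circ e)^j,\ch_{2j}(x)\bigr\rangle,\]
where $t\circ e$ is viewed as a class in $H^2(\ov G;\R)$. In particular, this is a polynomial in $t$.
\end{prop}
\begin{proof}
Let $\mathbf G$ be the real Mal'cev completion of $G$, and let $\mathbf Z=Z\otimes\R$ be its center. The nilmanifold $M=\mathbf G/G\mathbf Z$ is a classifying space for $\ov G$. Let $B$ be a ball containing $0$ and $t$.

Extend the canonical homomorphism $G\to U(A_B)$ to $G\mathbf Z$ by sending $z\in\mathbf Z$ to the function $s\mapsto e^{2\pi i s(z)}$. We obtain a bundle of $A_B$-modules
\[\mathcal L=\mathbf G\times_{G\mathbf Z}A_B\longrightarrow M.\]
Its evaluation $\mathcal L_0$ is the Mishchenko bundle. Write $x=\mu(y)$ with $y\in K_0(M)$. Pairing $y$ with $\mathcal L$ gives a class in $K_0(A_B)$ that evaluates to $x$ at $0$. So $x_t$ is the pairing of $y$ with $\mathcal L_t$.

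Choose a connection on the principal bundle $\mathbf G\to M$. Its curvature is a $\mathbf Z$-valued $2$-form $\omega$ on $M$. This is also the curvature of the torus bundle $\mathbf G/G\to M$, so it represents $\pm e$. The induced connection on $\mathcal L_t$ has scalar curvature $2\pi i\,(t\circ\omega)$.

We now use Schick's index theorem \cite{Sch05}. It concerns a bundle $\mathcal E$ of finitely generated projective Hilbert modules over a unital $C^*$-algebra with a tracial state $\tau$. It states that the $\tau$-index of a Dirac operator twisted by $\mathcal E$ is given by the Atiyah--Singer formula, with $\ch(\mathcal E)$ computed by applying $\tau$ to the exponential of the curvature. Apply it to a geometric cycle representing $y$. Since the curvature of $\mathcal L_t$ is scalar, its Chern character is $\exp(\pm\,t\circ e)$ for every $\tau$, and the formula follows.
\end{proof}

\subsection{Linearity on the center.}
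Let $\Phi:C^*(G)\to C^*(H)$ be a pointed isomorphism. It restricts to an isomorphism of the centers $C^*(Z(G))\to C^*(Z(H))$. By Lemma \ref{lem:derived}, it induces a pointed isomorphism $\ov\Phi:C^*(\ov G)\to C^*(\ov H)$.

Every unitary function on a torus is homotopic to a unique character. Hence there is a group isomorphism $\alpha:Z(G)\to Z(H)$ such that $\Phi(z)$ is homotopic to $\alpha(z)$ in the center of $C^*(H)$.

\begin{prop}\label{prop:linear}
With this notation:
\begin{enumerate}
\item[(i)] $\Phi(z)=\alpha(z)$ for every $z\in Z(G)\cap\Gamma_2(G)$.
\item[(ii)] $\alpha\bigl(e_G(\ch_2x)\bigr)=e_H(\ch_2\ov\Phi_*x)$ for every $x\in K_0(C^*(\ov G))$.
\end{enumerate}
\end{prop}
\begin{proof}
On the center, $\Phi$ is composition with a homeomorphism $\wh{Z(H)}\to\wh{Z(G)}$ that preserves the identity. Lift it to a homeomorphism
\[\psi:\Hom(Z(H),\R)\to\Hom(Z(G),\R),\qquad\psi(0)=0.\]
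By the definition of $\alpha$, the function $t\mapsto\psi(t)-t\circ\alpha$ is periodic, and hence bounded.

If $B$ is a closed ball containing $0$, then $\psi(B)$ is compact and contractible. The maps $\Phi$ and $\psi$ induce an isomorphism $A^G_{\psi(B)}\to A^H_B$ that respects evaluations and is $\ov\Phi$ at $0$. For $t\in B$, it therefore sends $x_{\psi(t)}$ to $(\ov\Phi_*x)_t$. Proposition \ref{prop:index} applies to all tracial states, so
\begin{equation}\label{eq:poly}
p^G_x(\psi(t))=p^H_{\ov\Phi_*x}(t)\qquad\text{for all }t.
\end{equation}

Let $z\in Z(G)\cap\Gamma_2(G)$. Since $\ch$ is a rational isomorphism, we can choose $x$ with $\ch(x)$ concentrated in degree $2$ and $e_G(\ch_2x)=mz$ for some integer $m\neq0$. Then the left side of \eqref{eq:poly} is $\pm m\,\psi(t)(z)$. So $\psi(t)(z)-t(\alpha(z))$ is a polynomial in $t$. It is bounded and vanishes at $0$, so it is zero. Exponentiating gives (i).

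For arbitrary $x$, the value $p_x^G(s)$ depends only on the restriction of $s$ to $Z(G)\cap\Gamma_2(G)$. We have just seen that $\psi(t)$ and $t\circ\alpha$ agree there. Thus \eqref{eq:poly} becomes the polynomial identity $p^G_x(t\circ\alpha)=p^H_{\ov\Phi_*x}(t)$. Its linear term is (ii).
\end{proof}

\subsection{Recovering the bracket.}

\begin{thm}\label{thm:lie}
Let $G$ be a finitely generated torsion-free nilpotent group and let $H$ be a discrete group with $C^*(G)\cong C^*(H)$. Then $H$ is finitely generated, torsion-free and nilpotent, and $\gr(G)\cong\gr(H)$ as graded Lie rings.
\end{thm}
\begin{proof}
Choose a pointed isomorphism $\Phi$. By Proposition \ref{prop:hirsch}, $H$ has the stated properties and has the same class $c$ as $G$. Put $G_k=G/\Gamma_{k+1}(G)$ and $H_k=H/\Gamma_{k+1}(H)$.

\medskip
\noindent\textbf{Claim 1.} \emph{For $1\leq k\leq c$, the map $\Phi$ induces a pointed isomorphism $\Phi_k:C^*(G_k)\to C^*(H_k)$. For $k\geq2$, it restricts to a group isomorphism $\alpha_k:\gr_k(G)\to\gr_k(H)$.}

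Suppose $c\geq2$. Then $\Gamma_c(G)\leq Z(G)\cap\Gamma_2(G)$. By Proposition \ref{prop:linear}(i), $\Phi$ maps $\Gamma_c(G)$ isomorphically onto a central subgroup $Y$ of $H$. It therefore induces a pointed isomorphism $C^*(G_{c-1})\to C^*(H/Y)$. By Proposition \ref{prop:hirsch}, $H/Y$ is torsion-free of class $c-1$. Hence $\Gamma_c(H)\leq Y$. The same argument for $\Phi^{-1}$ gives the reverse inclusion. This yields $\alpha_c$ and $\Phi_{c-1}$, and the claim follows by descending induction.

\medskip
The groups $G_1=\gr_1(G)$ and $H_1=\gr_1(H)$ are free abelian. Let $\alpha_1:\gr_1(G)\to\gr_1(H)$ be the isomorphism for which $\Phi_1(v)$ is homotopic to $\alpha_1(v)$. Thus, for every $k\geq1$ and $z\in\gr_k(G)$, the unitaries $\Phi_k(z)$ and $\alpha_k(z)$ are homotopic in the center of $C^*(H_k)$.

\medskip
\noindent\textbf{Claim 2.} \emph{For $2\leq k\leq c$, $z\in\gr_{k-1}(G)$ and $v\in\gr_1(G)$, we have $\alpha_k[z,v]=[\alpha_{k-1}z,\alpha_1v]$.}

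Replacing $G$, $H$ and $\Phi$ by $G_k$, $H_k$ and $\Phi_k$, we may assume $k=c$. Then $\ov G$ and $\ov H$ are quotients of $G_{k-1}$ and $H_{k-1}$, and $\ov\Phi$ is induced by $\Phi_{k-1}$. We use bars for images in $\ov G$ and $\ov H$, and in their homology.

Lift $v$ to $g\in G$. The image of $\Phi_*[g]$ in $K_1(C^*(H_1))$ is $[\alpha_1v]$. Since $H_1(H;\Q)=\gr_1(H)\otimes\Q$, naturality of $\ch$ gives $\ch_1(\Phi_*[g])=\alpha_1v$. Passing to $\ov H$, we get
\[\ch_1(\ov\Phi_*[\ov g])=\ov{\alpha_1v}.\]

The element $\ov z$ is central in $\ov G$, so we may form $x=\ov z\cdot[\ov g]\in K_0(C^*(\ov G))$. The unitary $\ov\Phi(\ov z)$ is homotopic in the center to $\ov{\alpha_{k-1}z}$. Therefore
\[\ov\Phi_*x=\ov{\alpha_{k-1}z}\cdot\ov\Phi_*[\ov g].\]
By \eqref{eq:product} and \eqref{eq:commutator},
\[e_G(\ch_2x)=\pm[z,v],\qquad e_H(\ch_2\ov\Phi_*x)=\pm[\alpha_{k-1}z,\alpha_1v],\]
with the same sign. Proposition \ref{prop:linear}(ii) now proves the claim, since $\gr_k(H)$ is torsion-free.

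\medskip
Let $\beta=\bigoplus_k\alpha_k$, an isomorphism of graded abelian groups. Consider the elements $y\in\gr(G)\otimes\Q$ such that $\beta[w,y]=[\beta w,\beta y]$ for all $w$. By the Jacobi identity, they form a Lie subalgebra. By Claim 2, this subalgebra contains $\gr_1(G)$, so it is everything. Thus $\beta$ is an isomorphism of graded Lie rings.
\end{proof}

\section{$C^*$-(super)rigidity properties for nilpotent groups}

We begin with the geometric consequences of Theorem \ref{thm:lie}.

\begin{cor}
Let $G$ be finitely generated, torsion-free and nilpotent, and suppose $C^*(G)\cong C^*(H)$.
\begin{enumerate}
\item[(i)] The asymptotic cones of $G$ and $H$ are bi-Lipschitz homeomorphic.
\item[(ii)] If $G$ and $H$ are both lattices in Carnot groups, then they have isomorphic finite index subgroups.
\end{enumerate}
\end{cor}
\begin{proof}
By \cite{Pan83}, the asymptotic cone of $G$ is the Carnot group with Lie algebra $\gr(G)\otimes\R$, equipped with a Carnot--Carath\'eodory metric. Any two such metrics are bi-Lipschitz equivalent. This gives (i).

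A rational Lie algebra is Carnot if its extension to $\R$ is Carnot \cite{Cor16}. So in (ii) the rational Mal'cev algebras of $G$ and $H$ are $\gr(G)\otimes\Q$ and $\gr(H)\otimes\Q$. These are isomorphic, and the rational Mal'cev algebra determines the commensurability class.
\end{proof}

Our first family of superrigid groups contains every finitely generated torsion-free $2$-step nilpotent group, and every free nilpotent group of finite rank and class at least $2$. It also contains the quotients of these free nilpotent groups by arbitrary isolated subgroups of the last lower central term.

\begin{thm}
Let $G$ be finitely generated, torsion-free and nilpotent of class $c\geq2$. If $G/\Gamma_c(G)$ is free nilpotent of class $c-1$, then $G$ is $C^*$-superrigid.
\end{thm}
\begin{proof}
Let $F$ be the free nilpotent group of class $c$ and the same rank as $G/\Gamma_c(G)$. Put $L=\gamma_c(F)$. Lift an isomorphism $F/L\to G/\Gamma_c(G)$ to a homomorphism $u_G:F\to G$. As $\Gamma_c(G)$ is central, multiplication gives
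\begin{equation}\label{eq:pushout}
G\cong\bigl(F\times\gr_c(G)\bigr)\big/\{(w,u_G(w)^{-1}):w\in L\}.
\end{equation}

Suppose $C^*(G)\cong C^*(H)$, and let $\beta:\gr(G)\to\gr(H)$ be an isomorphism. Choose $u_H:F\to H$ so that $\gr(u_H)=\beta\circ\gr(u_G)$ in degree one. By the Magnus--Witt theorem, $\gr(F)$ is generated in degree one and $L=\gr_c(F)$. So the equality holds in all degrees.

It follows that $u_H$ induces an isomorphism $F/L\to H/\Gamma_c(H)$, and that $u_H=\beta\circ u_G$ on $L$. Hence $H$ also has a description \eqref{eq:pushout}, and $\mathrm{id}\times\beta$ induces an isomorphism $G\to H$.
\end{proof}

The second family has a defining relation in degree $2$, whatever the class. The proof uses the classical method of successive approximation for a surface relator.

\begin{thm}
Let $\pi$ be the fundamental group of a closed orientable surface. Then $\pi/\gamma_{c+1}(\pi)$ is $C^*$-superrigid for every $c\geq1$.
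\end{thm}
\begin{proof}
Let $G=\pi/\gamma_{c+1}(\pi)$. By Labute \cite{Lab70}, the lower central factors of $\pi$ are torsion-free. So $G$ is torsion-free, and $\gr(G)$ is generated over $\Z$ in degree one.

Suppose $C^*(G)\cong C^*(H)$, and identify $\gr(H)$ with $\gr(G)$. Lift the standard basis of $\gr_1$ to elements $a_i,b_i\in H$. Any such lifts generate $H$, and $r=\prod_i[a_i,b_i]$ lies in $\Gamma_3(H)$.

Suppose $r\in\Gamma_k(H)$ with $k\geq3$. Since $\gr_k=[\gr_1,\gr_{k-1}]$, there are $u_i,v_i\in\Gamma_{k-1}(H)$ with
\[r\equiv\prod_i[a_i,u_i][v_i,b_i]\pmod{\Gamma_{k+1}(H)}.\]
Replace $a_i$ by $a_iv_i^{-1}$ and $b_i$ by $b_iu_i^{-1}$. These elements lift the same basis. Because $2k-2\geq k+1$, the new value of $r$ lies in $\Gamma_{k+1}(H)$.

After finitely many steps, $r=1$. We obtain a surjection $G\to H$. Its kernel has Hirsch length zero and $G$ is torsion-free, so it is an isomorphism.
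\end{proof}

\begin{rmk}
Non-commensurable nilpotent groups can have the same graded Lie ring, and Theorem \ref{thm:lie} does not separate such groups. For virtually nilpotent groups in general, we have recovered the dimension of each graded piece but not the bracket. The obstacle is that the classes $[g]$ used in Claim 2 can vanish rationally in the $K$-theory of a finite extension.
\end{rmk}

\end{document}
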